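\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27truemm]{geometry}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\bpsi}{\boldsymbol{\psi}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\cyc}[1]{\langle #1\rangle}
\newcommand{\dets}{{\det}^{*}}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Cok}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Cl}{Cl}
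\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\cha}{char}
\DeclareMathOperator{\lead}{lead}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\newtheorem{rem}[thm]{Remark}

\title[The minus eTNC via the classical main conjecture]
{The minus component of the equivariant Tamagawa number conjecture via the classical main conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the $p$-part of the minus component of the equivariant Tamagawa number conjecture for $\G_m$, for all abelian CM-extensions and all odd primes $p$.
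The earlier proofs rest on the group ring valued form of Ribet's method due to Dasgupta and Kakde.
We use instead the main conjecture proved by Wiles in 1990, one character at a time and only up to powers of $p$.
The $\mu$-invariants and the trivial zeros are both handled by auxiliary tame primes and elementary algebra.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

Let $H/F$ be a finite abelian extension with $F$ totally real and $H$ a CM-field, and let $p$ be an odd prime.
The equivariant Tamagawa number conjecture of Burns and Flach \cite{BF} for $\G_m$ expresses the determinant of an arithmetic complex of $\Gal(H/F)$-modules through leading terms of $L$-functions at $s=0$.
We write eTNC$_p^-$ for the $p$-part of its minus component.

The traditional approach starts from the Iwasawa main conjecture, proved by Wiles \cite{Wil}, and meets two obstacles.
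First, Wiles's theorem concerns one character at a time, and the passage to group rings has required the vanishing of a $\mu$-invariant (see, e.g., \cite{GP}).
Second, trivial zeros obstruct the descent from the cyclotomic tower to $H$.
For instance, Burns, Kurihara, and Sano \cite{BKS17} assume both that $\mu=0$ and that there is at most one trivial zero.

Dasgupta and Kakde \cite{DK} bypassed the main conjecture.
They proved a strong form of the Brumer--Stark conjecture by developing Ribet's method for group ring valued Hilbert modular forms.
Atsuta and Kataoka \cite[Theorem 1.1]{AK} reworked that construction and obtained the eTNC$_p^-$ under any one of three conditions:
some $p$-adic prime is at most tamely ramified in $H/F$;
the largest subextension in which all $p$-adic primes split completely is totally real;
or the Galois closure $H^{\mathrm{cl}}$ of $H/\Q$ is not contained in $H^{\mathrm{cl},+}(\mu_p)$.
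Bullach, Burns, Daoud, and Seo \cite{BBDS} deduced the unconditional statement from the main theorem of \cite{DK} and a general theory of Euler systems.
Dasgupta, Kakde, and Silliman \cite{DKS} shortened that deduction and included $p=2$.
All these proofs depend on the construction of \cite{DK}, and so does the removal of the hypothesis $\mu=0$ from the equivariant main conjecture in \cite{JN}.

In this paper we return to the traditional approach and remove both obstacles directly.
This gives a new proof of the following theorem, which contains \cite[Theorem 1.1]{AK}.

\begin{thm}\label{thm:main}
The eTNC$_p^-$ holds for every finite abelian CM-extension $H/F$ and every odd prime $p$.
\end{thm}

\begin{rem}
Besides class field theory, Galois cohomology, and Chebotarev's theorem, the proof has three arithmetic inputs.
They are the analytic class number formula, the integrality of Stickelberger elements \cite{CN,DR}, and Wiles's theorem with $p$ inverted (Theorem \ref{thm:Wiles}).
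Modular forms enter only through these classical results.
We use neither the results of \cite{AK,BBDS,DK,DKS,JN} nor the Gross--Stark conjecture.
Unlike \cite{DKS}, we do not treat $p=2$.
\end{rem}

\subsection{The statement of the eTNC}\label{ss:form}

\subsubsection{Notation}

We fix an isomorphism $\C\simeq\C_p$ and write $\varepsilon$ for the $p$-adic cyclotomic character.
For a finite prime $v$ of $F$, let $\F_v$ be the residue field, $N(v)$ its order, and $\varphi_v$ an arithmetic Frobenius.

Let $\Sigma$ be a finite set of places of $F$ containing the infinite and the $p$-adic places.
Let $G_{F,\Sigma}$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$.
Let $\Sigma'$ be a non-empty finite set of primes disjoint from $\Sigma$; we often suppress it from the notation.
We put
\[
L_\Sigma^{\Sigma'}(\psi,s)=\prod_{v\in\Sigma'}(1-\psi(\varphi_v)N(v)^{1-s})\prod_{v\notin\Sigma}(1-\psi(\varphi_v)N(v)^{-s})^{-1},
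\]
and we write $L^*(\psi)$ for the leading coefficient of $L_\Sigma^{\Sigma'}(\psi^{-1},s)$ at $s=0$.

\subsubsection{The Stickelberger element and the complex}

Let $R$ be a finite product of complete noetherian local rings with finite residue fields of characteristic $p$.
Let $\Psi:G_{F,\Sigma}\to R^\times$ be a continuous character that is \emph{odd}, meaning that it sends every complex conjugation to $-1$.

By \cite{CN,DR}, for each finite abelian $K/F$ unramified outside $\Sigma$, there is an element of $\Z_p[\Gal(K/F)]$ whose value at every character $\psi$ is $L_\Sigma^{\Sigma'}(\psi^{-1},0)$.
Applying $\Psi$ to the limit of these elements defines
\[
\theta_\Sigma(\Psi)\in R.
\]
This definition remains valid when $\Sigma$ omits some $p$-adic primes.

On the algebraic side we put
\[
C_\Sigma(\Psi)=\Cone\Bigl(\RG(G_{F,\Sigma},R(\Psi^{-1}\varepsilon))\to\bigoplus_{v\in\Sigma'}\RG(\F_v,R(\Psi^{-1}\varepsilon))\Bigr)[-1].
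\]
A square matrix $M$ over $R$ \emph{represents} $C_\Sigma(\Psi)$ if we are given an isomorphism, in the derived category, between $C_\Sigma(\Psi)$ and the complex $[R^d\xrightarrow{M}R^d]$ in degrees $1$ and $2$.
Such matrices exist by Lemma \ref{lem:matrix}.

\subsubsection{The conjecture}

Put $G=\Gal(H/F)$, and let $\bpsi$ be the tautological character with values in the minus part $\Z_p[G]^-$.
Suppose that $\Sigma$ contains the primes ramified in $H/F$.
Shapiro's lemma, Kummer theory, and class field theory give
\begin{equation}\label{eq:coh}
\begin{gathered}
H^1(C_\Sigma(\bpsi))=(\Z_p\otimes\OO_{H,\Sigma}^{\times,\Sigma'})^-,\\
0\to(\Z_p\otimes\Cl_{H,\Sigma}^{\Sigma'})^-\to H^2(C_\Sigma(\bpsi))\to(\Z_p\otimes X_{H,\Sigma})^-\to0.
\end{gathered}
\end{equation}
Here $\OO_{H,\Sigma}^{\times,\Sigma'}$ is the group of $\Sigma$-units congruent to $1$ at the primes above $\Sigma'$, $\Cl_{H,\Sigma}^{\Sigma'}$ is the corresponding ray class group of $\OO_{H,\Sigma}$, and $X_{H,\Sigma}$ is the group of divisors of degree zero supported above $\Sigma$.

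Let $\psi$ be an odd character of $G$, and let $M$ represent $C_\Sigma(\psi)$.
Dirichlet's regulator $x\mapsto-\sum_w\log|x|_w\,w$ induces an isomorphism $\Ker M\to\Coker M$ over $\C_p$.
Extend it to an endomorphism $\mathrm{Reg}$ of $\C_p^d$ by means of a projection onto $\Ker M$ and a section of $\C_p^d\to\Coker M$, and put
\[
\dets M=\det(M+\mathrm{Reg})\in\C_p^\times.
\]
This does not depend on the projection or the section.

\begin{conj}[The eTNC$_p^-$]\label{conj}
There is a matrix $M$ representing $C_\Sigma(\bpsi)$ such that $\dets\psi(M)=L^*(\psi)$ for all odd characters $\psi$ of $G$.
\end{conj}

This is the standard formulation, \cite[Conjecture 3.1]{BKS16} and \cite[\S2]{BKS17}, written in bases.
Indeed, $C_\Sigma(\bpsi)[1]$ is the minus part of the $p$-adic complex used there, and the equalities say that the basis of its determinant defined by $M$ is the zeta element.
The validity of the conjecture is independent of $(\Sigma,\Sigma')$ \cite[\S3]{BKS16}.
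We recover the version with Fitting ideals used in \cite{AK} in \S\ref{ss:Fitt}.

\subsection{Two finer theorems}\label{ss:finer}

Let $F_\infty/F$ be the cyclotomic $\Z_p$-extension.
Let $\cyc{\cdot}:G_F\to\Z_p[[T]]^\times$ be the character of $\Gal(F_\infty/F)$ that sends a fixed topological generator to $1+T$.
For a character $\xi$ we put $\xi_T=\xi\cyc{\cdot}$.
The following two theorems correspond to the two obstacles.

\begin{thm}\label{thm:div}
Let $R$ be a local $\Z_p$-algebra, finite and free over $\Z_p$, that is generated by the values of an odd character $\xi$ of $G_{F,\Sigma}$ of finite order.
If $M$ represents $C_\Sigma(\xi_T)$, then $\det M$ divides $\theta_\Sigma(\xi_T)$ in $R[[T]]$.
\end{thm}

\begin{thm}\label{thm:lead}
Let $\psi:G_{F,\Sigma}\to\ol{\Q}_p^\times$ be an odd character of finite order.
Let $M$ represent $C_\Sigma(\psi_T)$, and write $\theta_\Sigma(\psi_T)=u\det M$.
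Then
\[
L^*(\psi)=u(0)\,\dets M(0).
\]
\end{thm}

Without trivial zeros, Theorem \ref{thm:lead} is just evaluation at $T=0$.
In general it is a leading term formula of the type conjectured by Gross and proved in \cite{DKV}.

\subsection{The idea of the proof and the plan of the paper}\label{ss:outline}

To prove Theorem \ref{thm:div}, we twist $\xi$ by tamely ramified characters of order $p^n$ and let $n\to\infty$.
This creates a second variable $Y$ and two series $z(T,Y)$ and $\theta(T,Y)$, deforming $\det M$ and $\theta_\Sigma(\xi_T)$.
Wiles's theorem says that $z$ divides $\theta$, with $p$ inverted, on each line $Y=\zeta-1$ for $\zeta\in\mu_{p^\infty}$.
If $z=p+Y$, this is no information at all.
If $z=p+TY$, however, infinitely many of the lines meet the curve $z=0$, and $z$ must divide $\theta$ integrally.
The main point is that Chebotarev's theorem lets us prescribe the derivative in $Y$ well enough to be in the second situation.

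To prove Theorem \ref{thm:lead}, we twist $\psi$ by one tame character that destroys the trivial zeros.
This works unless $\psi$ factors through $\Gal(F(\mu_{p^\infty})/F)$.
In that case an induction theorem moves the question to a subfield of $\Q(\mu_{p^\infty})$, where there is no trivial zero at $p$.

Several ingredients have earlier sources.
The passage to the limit is the patching of Taylor and Wiles \cite{TW}, and the simultaneous choice of primes for a Selmer group and its dual is familiar from Kolyvagin systems \cite{MR}.
Avoiding trivial zeros by a tame twist is Wiles's idea \cite{Wil,WilB}, developed in \cite{Gre,AK,BBDS,DKS}.
We use it in \S\ref{ss:reduce} and in \S\ref{ss:generic}; the latter also resembles the two-variable argument of \cite{GS}.
To our knowledge, the new steps are the criterion of \S\ref{s:alg}, its application in \S\ref{s:patch}, and the change of base field in \S\ref{ss:cyclo}.

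In \S\ref{s:prelim} we collect standard facts, and in \S\ref{s:red} we deduce Theorem \ref{thm:main} from the two finer theorems.
Theorem \ref{thm:div} is proved in \S\S\ref{s:alg}--\ref{s:patch}, and Theorem \ref{thm:lead} in \S\ref{s:zero}.

\section{Properties of the complex}\label{s:prelim}

In this section we describe the matrices representing $C_\Sigma(\Psi)$, state Wiles's theorem, and construct the tame characters used for twisting.

\subsection{Matrices and residues}

\begin{lem}\label{lem:matrix}
The formation of $C_\Sigma(\Psi)$ commutes with change of $R$, and $C_\Sigma(\Psi)$ is represented by a square matrix.
A representing matrix over a quotient of $R$ lifts, together with the given isomorphism, to a representing matrix over $R$.
\end{lem}

\begin{proof}
We may assume that $R$ is local.
The complex is perfect and commutes with base change by \cite[\S1.6]{FK}.
Over the residue field, $H^0$ vanishes because $\Sigma'\neq\emptyset$, and $H^i$ vanishes for $i\geq3$ because $p$ is odd.
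The Euler characteristic is zero by Tate's formula, since $\Psi^{-1}\varepsilon$ is trivial on complex conjugations.
So the minimal complex is given by a square matrix.
Every representing matrix arises from the minimal one by adding an identity block and changing bases, and these operations lift.
\end{proof}

The definition of the complex and this lemma apply equally to representations of any rank on which all complex conjugations act as $-1$.

Suppose that $\Psi$ is unramified at a finite prime $v\in\Sigma$, possibly $p$-adic.
The inertia group at $v$ has $p$-cohomological dimension one.
Hence Kummer theory and the valuation of $F_v^{\mathrm{ur}}$ give a residue map
\[
\partial_v:C_\Sigma(\Psi)\to\RG(F_v,R(\Psi^{-1}\varepsilon))\to\RG(\F_v,R(\Psi^{-1}))[-1]
=\bigl[R\xrightarrow{1-\Psi(\varphi_v)^{-1}}R\bigr],
\]
which commutes with change of $R$.
For a set $V$ of such primes, let $C_{\Sigma\setminus V}(\Psi)$ be the mapping fibre of $(\partial_v)_{v\in V}$.
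If $V$ contains no $p$-adic prime, this agrees with the previous definition, by the Gysin triangle.

\begin{lem}\label{lem:block}
The complex $C_{\Sigma\setminus V}(\Psi)$ is represented by a square matrix.
For any such matrix $M'$, the complex $C_\Sigma(\Psi)$ is represented by a matrix
\begin{equation}\label{eq:block}
M=\begin{pmatrix}M'&B\\0&\diag(1-\Psi(\varphi_v)^{-1})_{v\in V}\end{pmatrix}
\end{equation}
for which $(\partial_v)_v$ is the projection to the last coordinates.
Moreover,
\[
\theta_\Sigma(\Psi)=\theta_{\Sigma\setminus V}(\Psi)\prod_{v\in V}(1-\Psi(\varphi_v)^{-1}).
\]
\end{lem}

\begin{proof}
As $\Psi$ is odd, $R(\Psi^{-1})$ has no coinvariants.
So $H^2(C_\Sigma(\Psi))$ surjects onto the sum of the local $H^2$ at $V$, by Poitou--Tate duality.
Thus $(\partial_v)_v$ is surjective on $H^2$, and the proof of Lemma \ref{lem:matrix} applies to the fibre.
The matrix \eqref{eq:block} describes the cone of the connecting morphism.
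The last formula follows from the definition.
\end{proof}

Let $\psi$ be an odd $\ol{\Q}_p$-valued character of finite order, and let $V$ be the set of primes of $\Sigma$ on whose decomposition groups $\psi$ is trivial.
By \eqref{eq:coh}, the residues at $V$ identify both cohomology groups of $\C_p\otimes C_\Sigma(\psi)$ with $\C_p^V$, and the regulator becomes $\diag(\log N(v))$.
Here the sign of the map to $X_{H,\Sigma}$ in \eqref{eq:coh} is the one given by the residues.
This is the usual sign, since it is the one that makes the conjecture independent of $\Sigma$.
For $M$ as in \eqref{eq:block} we therefore have
\begin{equation}\label{eq:star}
\dets M=\det M'\prod_{v\in V}\log N(v),\qquad
L^*(\psi)=\theta_{\Sigma\setminus V}(\psi)\prod_{v\in V}\log N(v).
\end{equation}

\subsection{The theorem of Wiles}

Let $K/F$ be a finite, totally real, abelian extension unramified outside $\Sigma$, and put $K_\infty=KF_\infty$.
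Let $\fX$ be the Galois group of the maximal abelian pro-$p$ extension of $K_\infty$ unramified outside $\Sigma$.
It is a torsion Iwasawa module.
Let $\zeta_\Sigma$ be the Deligne--Ribet pseudo-measure on $\Gal(K_\infty/F)$.
Its value at $\chi\varepsilon^j$, for $\chi$ of finite order and $j\geq1$, is the $\Sigma$-truncated value $L_\Sigma(\chi,1-j)$.

\begin{thm}[{Wiles \cite[Theorem 1.3]{Wil}}]\label{thm:Wiles}
Over $\Z_p[[\Gal(K_\infty/F)]][1/p]$, which is a finite product of principal ideal domains, the fractional ideal $\cha(\fX)\cha(\Z_p)^{-1}$ is generated by $\zeta_\Sigma$.
\end{thm}

The factors of this ring correspond to the characters of type $S$ in Wiles's terminology.
Adding a prime $v\nmid p$ to $\Sigma$ multiplies both sides by the same Euler factor.

\begin{cor}\label{cor:Wiles}
Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, and let $\psi:G_{F,\Sigma}\to\OO^\times$ be odd of finite order.
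If $M$ represents $C_\Sigma(\psi_T)$, then $\det M$ and $\theta_\Sigma(\psi_T)$ generate the same nonzero ideal of $\OO[[T]][1/p]$.
\end{cor}

\begin{proof}
The character $\Phi=\psi_T^{-1}\varepsilon$ factors through some $\Gal(K_\infty/F)$.
The linear dual of $\RG(G_{F,\Sigma},\OO[[T]](\Phi))$ computes the group homology of $\OO[[T]](\Phi^{-1})$.
With $p$ inverted, $H_0$ and $H_1$ are the base changes of $\Z_p$ and $\fX$ along $\Phi$.
The group $H_2$ is torsion-free, and of rank zero by the Euler characteristic, so it vanishes.
Hence $\det M$ is a unit times $\Phi(\zeta_\Sigma)\prod_{v\in\Sigma'}(1-\Phi(\varphi_v))=\theta_\Sigma(\psi_T)$.
\end{proof}

\subsection{Tame characters}

For $n\geq1$ and a finite set $V$ of finite primes, let $W_{n,V}$ be the finite group of $x\in F^\times/F^{\times p^n}$ such that $\ord_v(x)\equiv0\pmod{p^n}$ for all finite $v\notin V$.
Let $\zeta$ be a primitive $p^n$-th root of unity.

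\begin{lem}\label{lem:tame}
Let $\fq\notin V$ be a prime not dividing $p$.
Suppose that $\varphi_\fq$ fixes $\zeta$ and multiplies $x^{1/p^n}$ by $\zeta^{-\sum_{v\in V}\ord_v(x)}$ for every $x\in W_{n,V}$.
Then there is a character $\rho:G_F\to\Z/p^n$ that is unramified outside $\fq$, is surjective on the inertia group at $\fq$, and satisfies $\rho(\varphi_v)=1$ for all $v\in V$.
\end{lem}

\begin{proof}
On the ideles that are units outside $V$, consider the character
\[
x\mapsto\sum_{v\in V}\ord_v(x_v)+\log_\zeta\bigl(x_\fq^{(N(\fq)-1)/p^n}\bmod\fq\bigr)\in\Z/p^n.
\]
It kills the image of $W_{n,V}$ by hypothesis.
So it defines a character of an open subgroup of the idele class group modulo $p^n$-th powers.
Since $\Z/p^n$ is self-injective, the character extends to the whole group, and class field theory gives $\rho$.
\end{proof}

\section{Reduction to the finer theorems}\label{s:red}

In this section we assume Theorems \ref{thm:div} and \ref{thm:lead}.

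\subsection{The class number formula and the proof of Theorem \ref{thm:main}}

Let $M$ represent $C_\Sigma(\bpsi_T)$, with size at least one.
Theorem \ref{thm:div}, applied to the local factors of $\Z_p[G]^-$, gives $u\in\Z_p[G]^-[[T]]$ with $\theta_\Sigma(\bpsi_T)=u\det M$.
By Theorem \ref{thm:lead},
\begin{equation}\label{eq:u}
L^*(\psi)=\psi(u(0))\,\dets\psi(M(0))
\end{equation}
for every odd character $\psi$ of $G$.

We conclude by the usual argument (cf.\ \cite{Gre}).
The product $\prod_\psi\dets\psi(M(0))$ is the value of $\dets$ on $M(0)$ viewed as a matrix over $\Z_p$.
By \eqref{eq:coh}, it equals, up to $\Z_p^\times$, the order of $(\Z_p\otimes\Cl_{H,\Sigma}^{\Sigma'})^-$ times the determinant of the minus part of the regulator in integral bases.
The same is true of $\prod_\psi L^*(\psi)$, by the analytic class number formulas for $H$ and $H^+$.
So the norm $\prod_\psi\psi(u(0))$ lies in $\Z_p^\times$, and $u(0)$ is a unit.
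Multiplying one row of $M(0)$ by $u(0)$ is therefore a change of basis.
By \eqref{eq:u}, the resulting matrix is as required in Conjecture \ref{conj}.
\qed

\subsection{The formulation by Fitting ideals}\label{ss:Fitt}

In \cite{AK} the eTNC$_p^-$ is written as $\Fitt(\Z_p\otimes\Omega_\Sigma^{\Sigma'})=(\theta_\Sigma^{\Sigma'})$.
There $\Sigma$ need not contain the $p$-adic primes, and $\Sigma'$ may contain tamely ramified primes.
For completeness we derive this version from the standard one.
We use the definitions of \cite[\S\S1.1, 2.2, 2.5]{AK} in this subsection only; nothing below depends on it.

Put $e_v=\nu_{I_v}/\#I_v$ and $h_v'=1-N(v)e_v\varphi_v^{-1}$.
The Ritter--Weiss construction (see \cite[Appendix A]{DK}) gives a free $\Z_p[G]^-$-module $P=\Z_p\otimes\Ker(\theta_V)^-$ and an isomorphism
\[
\Q_p\otimes P\simeq\bigoplus_{v\in S'_f\setminus\{v_0\}}\Q_p\otimes W_v^-.
\]
Let $\Delta$ be its determinant with respect to a basis of $P$ and the bases $w_v=(1-e_v\varphi_v^{-1},1)$.
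The map whose cokernel defines $\Omega_\Sigma^{\Sigma'}$ sends $w_v$ to $h_v$ if $v\in\Sigma$, and to $1$ otherwise.
So the desired formula says that $(\Delta)=(\omega^{\Sigma'})$.

If $\Sigma$ contains all ramified primes, this follows from Kurihara's restatement of the standard conjecture \cite[Conjecture 3.4 and Proposition 3.5]{Kur}.
Indeed, that restatement provides a basis of $P$ for which, on passing to the field cut out by any odd $\psi$, one has $\psi(\Delta)=L^{\Sigma'}(\psi^{-1},0)$.

Any other pair is linked to such a pair by two operations: adding an unramified prime $v$ to $\Sigma'$, and moving a tame prime $v$ from $\Sigma$ to $\Sigma'$.
Each multiplies $\omega^{\Sigma'}$ by the non-zero-divisor $h_v'$, and we check that it does the same to $(\Delta)$.
The first operation replaces $P$ by a submodule with quotient $\Z_p[G]^-/(h_v')$, as required.
The second replaces $P$ by the kernel of a surjection onto $\Z_p\otimes(V_v/U^1_{H_v})^-$.
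If $v\mid p$, or on a component where the prime-to-$p$ part of $I_v$ acts non-trivially, this module is free on $w_v$ and $h_v'$ is a unit.
On the other components we use the tame relation $\sigma\tau=\tau^{N(v)}\sigma$.
It presents the module by two generators $d\sigma,d\tau$ and one relation
\[
(1-\tau)\,d\sigma+\bigl(\sigma-1-(N(v)-1)e_v\bigr)\,d\tau=0.
\]
The generators map to $(\sigma-1+e_v)w_v$ and $(\tau-1)w_v$.
Since
\[
\bigl(\sigma-1-(N(v)-1)e_v,\ \tau-1\bigr)=h_v'\cdot(\sigma-1+e_v,\ \tau-1),
\]
the removed module has determinant $1/h_v'$ relative to $w_v$.
So $(\Delta)$ is again multiplied by $h_v'$.

\section{A criterion for divisibility}\label{s:alg}

This section is purely algebraic.
In \S\ref{ss:crit} we give a condition on $z$ under which divisibility on the lines $Y=\zeta-1$ implies divisibility.
In \S\ref{ss:det} we verify the condition for certain determinants.

Let $\OO$ be the ring of integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $k$.
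Let $\cE$ be the $\varpi$-adic completion of $\OO((T))$.
It is a complete discrete valuation ring with residue field $k((T))$, and a bar denotes reduction modulo $\varpi$.
For $0\neq x\in\cE$, let $\mu(x)$ be the $\varpi$-adic valuation of $x$, and let $\lambda(x)$ be the $T$-adic order of the reduction of $\varpi^{-\mu(x)}x$.
Then $(\mu,\lambda)$ is a valuation with values in $\Z^2$, ordered lexicographically.
We extend it to an algebraic closure of $\cE[1/p]$, with values in $\Q^2$.
Note that $\lambda\geq0$ on $\OO[[T]]\setminus\{0\}$.

\begin{defn}
A series $z\in\cE[[Y]]$ is \emph{$\lambda$-negative} if $\ol z\neq0$ and every root $y$ of its Weierstrass polynomial is nonzero and satisfies $\lambda(y)<0$.
\end{defn}

For example, $p+TY$ is $\lambda$-negative and $p+Y$ is not.

\subsection{The criterion}\label{ss:crit}

\begin{prop}\label{prop:crit}
Let $z,\theta\in\OO[[T,Y]]$, where $z$ is $\lambda$-negative.
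Suppose that $z(T,\zeta-1)$ divides $\theta(T,\zeta-1)$ in $\OO[\zeta][[T]][1/p]$ for every $\zeta\in\mu_{p^\infty}$ with $z(T,\zeta-1)\neq0$.
Then $z$ divides $\theta$ in $\OO[[T,Y]]$.
\end{prop}

\begin{proof}
Let $g\in\cE[Y]$ be the Weierstrass polynomial of $z$, of degree $s$.
By Weierstrass division, $\theta/z=q+r/g$ with $q\in\cE[[Y]]$, $r\in\cE[Y]$, and $\deg r<s$.
Expanding $1/g=Y^{-s}\sum_{j\geq0}(1-Y^{-s}g)^j$, we obtain
\[
\theta/z=\sum_{i\in\Z}u_iY^i,\qquad u_i\in\cE.
\]
Here $\mu(u_{-i})\geq i/s-1$ for $i\geq1$, and there are no negative powers if $s=0$.
If $\zeta$ has large order, then $y=\zeta-1$ satisfies $s\mu(y)<1$.
So $z(T,y)\neq0$, and the series converges at $Y=y$ to $\theta(T,y)/z(T,y)$.

We first show that every $u_i$ lies in $\OO[[T]]$.
Fix $j<0$, and let $c_i\in\OO$ be the coefficient of $T^j$ in $u_i$.
By hypothesis $\sum_ic_i(\zeta-1)^i=0$ for all $\zeta$ of large order.
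Suppose that the $c_i$ are not all zero, and let $i_0$ be the least index at which $\mu(c_i)$ is minimal.
By the growth estimate, there is $\eta>0$ with $\mu(c_i)-\mu(c_{i_0})\geq\eta(i_0-i)$ for all $i<i_0$.
When $\mu(\zeta-1)<\eta$, the term of index $i_0$ has strictly smaller valuation than all the others.
This is a contradiction.

It remains to show that $r=0$.
Otherwise, let $f$ be the monic denominator of $r/g$ in lowest terms, of degree $t\geq1$.
It is the characteristic polynomial of the shortest linear recurrence satisfied by $(u_{-i})_{i\geq1}$.
Hence the Hankel determinants $\Delta_i=\det(u_{-i-a-b})_{0\leq a,b<t}$ satisfy
\[
\Delta_1\neq0,\qquad\Delta_{i+1}=(-1)^tf(0)\Delta_i.
\]
Since $\pm f(0)$ is a product of roots of $g$, we have $\lambda(f(0))<0$.
So $\lambda(\Delta_i)\to-\infty$, which is impossible because $\Delta_i\in\OO[[T]]$.
\end{proof}

\subsection{Determinants satisfying the criterion}\label{ss:det}

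Let $M_0$ be a square matrix over $\cE$ with $\det M_0\neq0$, and put $s=\dim\Ker\ol{M}_0$.
Fix a nonzero $e\in\varpi\OO$ and an isomorphism $b:k((T))^s\to\Coker\ol{M}_0$.

\begin{prop}\label{prop:det}
For every $a$ in a non-empty Zariski open subset of the space $\Hom(\Ker\ol{M}_0,k((T))^s)$, and every integer $h$ that is large in terms of $M_0,e,b,a$, the following holds.
Let $M$ be any matrix over $\cE[[Y]]$ of the form
\begin{equation}\label{eq:shape}
M\equiv\begin{pmatrix}M_0&B\\0&e1_s\end{pmatrix}+Y\begin{pmatrix}*&*\\A&*\end{pmatrix}\pmod{Y^2},
\end{equation}
where $\ol B$ induces $b$ and $\ol A$ restricts to $T^ha$ on $\Ker\ol{M}_0$.
Then $\det M$ is $\lambda$-negative.
\end{prop}

\begin{proof}
Choose bases in which $M_0=\diag(1,D)$, with $D$ diagonal of size $s$ and $\ol D=0$.
Below, $*$ denotes unspecified matrices over $\cE[[Y]]$.
Eliminating the invertible block $1+Y*$ reduces $M$ to
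\[
\begin{pmatrix}D+Y*&B_2+Y*\\YA_2+Y^2*&e+Y*\end{pmatrix},
\]
where $\ol B_2=b$ and $\ol A_2=T^ha$.
The block $B_2+Y*$ is also invertible.
Eliminate it, and multiply the remaining block on the left by $-B_2$.
Since $\ol e=0$ and $\ol D=0$, we find that $\det M$ is a unit times
\[
\sum_{j\geq0}z_jY^j=\det(eD+YA'+Y^2*),\qquad\text{where }\ol{A'}=-T^hba.
\]

Write $eD=\diag(\delta_1,\dots,\delta_s)$.
In terms of principal minors, the last determinant is
\[
\sum_{I\subset\{1,\dots,s\}}Y^{\#I}\det(A'+Y*)_I\prod_{i\notin I}\delta_i.
\]
Let $m_j$ be the least value of $\sum_{i\notin I}\mu(\delta_i)$ for $\#I=j$.
Then $m_0>m_1>\dots>m_s=0$.
So, for $j\leq s$, the coefficient $z_j$ is divisible by $\varpi^{m_j}$, and only sets with $\#I=j$ contribute to it modulo $\varpi^{m_j+1}$.
Thus
\[
\ol{\varpi^{-m_j}z_j}=T^{hj}w_j(ba),
\]
where $w_j$ is a non-trivial linear combination of the principal $j\times j$ minors and depends only on $eD$.
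The conditions $w_j(ba)\neq0$ for $0\leq j\leq s$ define a non-empty open set.
For $a$ in this set and $h$ large, we have $\mu(z_j)=m_j$ and
\[
\lambda(z_0)<\lambda(z_1)<\dots<\lambda(z_s).
\]

Let $y$ be a root of the Weierstrass polynomial.
Then $y\neq0$ and $\mu(y)>0$, so $\sum_{j>s}z_jy^j$ has larger $\mu$ than $z_sy^s$.
Hence two terms $z_iy^i$ and $z_jy^j$ with $i<j\leq s$ have the same value of $(\mu,\lambda)$.
This gives $(j-i)\lambda(y)=\lambda(z_i)-\lambda(z_j)<0$.
\end{proof}

\section{Auxiliary primes and the proof of Theorem \ref{thm:div}}\label{s:patch}

In this section we construct a matrix of the form \eqref{eq:shape} from tame twists of $\xi$.
Let $R$ and $\xi$ be as in Theorem \ref{thm:div}.
Put $\Psi=\xi_T$, and let $M_0$ represent $C_\Sigma(\Psi)$.
Let $k$ be the residue field of $R$; a bar now denotes reduction modulo the maximal ideal of $R$.

We shall use three simple facts.
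\begin{itemize}
\item The ring $R$ has finite index in the product of its quotients by minimal primes.
Each such quotient $\OO$ is generated over $\Z_p$ by roots of unity, so it is a discrete valuation ring with residue field $k$.
\item A power series $z$ over $R$ with $\ol z\neq0$ is a non-zero-divisor modulo $p^m$, because $R/p^m$ has a filtration with quotients $k$.
\item We have $\ol\Psi(\varphi_v)\neq1$ for every $v\nmid p$ at which $\ol\xi$ is unramified, because $v$ does not split completely in $F_\infty$.
\end{itemize}

\subsection{A preliminary reduction}\label{ss:reduce}

It is enough to prove the theorem in the following situation.

\begin{setting}\label{setting}
There are a finite prime $v_0\in\Sigma$ with $v_0\nmid p$, at which $\ol\xi$ is unramified, and an element $\tau$ of an inertia group at $v_0$, such that $e=1-\xi(\tau)^{-1}$ is a non-zero-divisor of $R$.
\end{setting}

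Indeed, given $m\geq1$, choose a prime number $\ell\equiv1\pmod{p^m}$ that is unramified in $F$ and lies below no prime of $\Sigma\cup\Sigma'$.
Let $\rho:G_F\to\Z/p^m$ come from a Dirichlet character of conductor $\ell$ and order $p^m$.
Add the primes above $\ell$ to $\Sigma$.
Then
\[
R'=R[x]/(1+x+\dots+x^{p^m-1}),\qquad\xi'=\xi x^\rho
\]
are as in Setting \ref{setting}, with $v_0\mid\ell$ and $e=1-x^{-1}$.
Apply the theorem to $\xi'$ and put $x=1$.
By Lemma \ref{lem:block}, $E\det M_0$ divides $E\theta_\Sigma(\Psi)$ in $(R/p^m)[[T]]$, where $E=\prod_{v\mid\ell}(1-\Psi(\varphi_v)^{-1})$.
We may cancel $E$ because $\ol E\neq0$.
Thus $\theta_\Sigma(\Psi)\in(\det M_0,p^m)$ for all $m$, and so $\theta_\Sigma(\Psi)\in(\det M_0)$.

From now on we assume Setting \ref{setting}.
Note that $\ol e=0$.

\subsection{The choice of Galois elements}\label{ss:Galois}

The $k[[T]]$-modules
\[
Z=\Ker\ol M_0=H^1(C_\Sigma(\ol\Psi)),\qquad Z'=\Coker\ol M_0=H^2(C_\Sigma(\ol\Psi))
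\]
have the same rank $s$, and $Z$ is free.
(The classical hypothesis $\mu=0$ corresponds to $s=0$.)
Put $k_n=k[[T]]/(T^{p^n})$.
Let $L_n$ be the field cut out by the image of $\ol\Psi$ in $k_n$, and put $L=\bigcup_nL_n$.
We define two homomorphisms on $G_{L(\mu_p)}$.

The first is evaluation of cocycles:
\[
\alpha:G_{L(\mu_p)}\to\Hom_{k[[T]]}(Z,k[[T]]),\qquad\alpha(g)(x)=x(g).
\]

For the second, Kummer theory over $L_n$ gives a map $\Cl_{L_n,\Sigma}^{\Sigma'}\to Z'\otimes k_n$.
Its cokernel is a subquotient of the $p$-torsion of the Brauer group of $\OO_{L_n,\Sigma}$.
This has bounded order, as $L$ has only finitely many finite primes above $\Sigma$.
Composing with the Artin maps and passing to the limit, we obtain a homomorphism with finite cokernel
\[
\beta:G_{L(\mu_p)}\to Z'.
\]
The connecting map of the Gysin triangle sends a prime to its ideal class, up to a universal sign.
We absorb that sign into $\beta$.

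Conjugation by $g\in G_F$ multiplies $\alpha$ by $\ol\Psi^{-1}\ol\varepsilon(g)$ and $\beta$ by $\ol\Psi(g)$.
The element $\tau$ lies in $G_{L(\mu_p)}$, and
\begin{equation}\label{eq:tau}
\alpha(\tau)=0,\qquad\beta(\tau)=0.
\end{equation}
The second equality holds because the ray class fields are unramified at $v_0$.
For the first, the restriction of $x\in Z$ to inertia at $v_0$ is an element of $H^0(\F_{v_0},k[[T]](\ol\Psi^{-1}))=0$.

Let $K\supset L(\mu_p)$ be the field cut out by $\xi$ and $\varepsilon$.

\begin{lem}\label{lem:image}
There are submodules $U\subset\Hom(Z,k[[T]])$ and $U'\subset Z'$ of finite index with the following property.
Every element of $U\times U'$ equals $(\alpha(g),\beta(g))$ for some $g\in G_K$ that fixes all $p$-power roots of all elements of $F^\times$.
\end{lem}

\begin{proof}
Let $\cY$ be the maximal abelian pro-$p$ quotient of $G_K$.
The values of $\ol\Psi$ generate $k[[T]]$ topologically, and $\ol\varepsilon$ takes values in $\F_p^\times$.
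So $\alpha(\cY)$ and $\beta(\cY)$ are $k[[T]]$-submodules, and the latter has finite index.

If $\alpha(\cY)$ had rank less than $s$, some nonzero $x\in Z$ would vanish on $G_K$.
Its class in the cohomology of $G_{F,\Sigma}$ would then come from the abelian group $\Gal(K/F)$.
It would therefore be killed by all the elements $\ol\Psi^{-1}\ol\varepsilon(g)-1$, and so be torsion.
But the free module $Z$ injects into the cohomology of $G_{F,\Sigma}$, since the terms $H^0(\F_v,-)$ vanish for $v\in\Sigma'$.
Hence $\alpha(\cY)$ also has finite index.

Choose $\gamma\in G_{F(\mu_p)}$ with $\cyc\gamma\neq1$, and put $\cY'=(\gamma-\varepsilon(\gamma))\cY$.
The Kummer characters $\cY\to\mu_{p^n}$ of elements of $F^\times$ are $G_F$-equivariant, so they kill $\cY'$.
The modules
\[
U=\alpha(\cY')=(\ol\Psi(\gamma)^{-1}-1)\alpha(\cY),\qquad U'=\beta(\cY')=(\ol\Psi(\gamma)-1)\beta(\cY)
\]
still have finite index.
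A complex conjugation acts as $1$ on $U$ and as $-1$ on $U'$.
As $p$ is odd, $\cY'$ maps onto $U\times U'$.
\end{proof}

Choose $b=(b_1,\dots,b_s)$ with the $b_i\in U'$ linearly independent.
For each quotient $\OO$ of $R$ by a minimal prime, the images of $\det M_0$ and $e$ are nonzero, by Corollary \ref{cor:Wiles} and Setting \ref{setting}.
So Proposition \ref{prop:det} applies.
There are finitely many such $\OO$ and the field $k((T))$ is infinite, so one pair $(a,h)$ serves for all of them.
Enlarging $h$, we may assume that the $s$ coordinates of $T^ha$ lie in $U$.
Lemma \ref{lem:image} then gives $g_1,\dots,g_s$ with
\begin{equation}\label{eq:g}
(\alpha(g_i))_i=T^ha,\qquad(\beta(g_i))_i=b.
\end{equation}

\subsection{The matrices at finite level}\label{ss:finite}

Fix $n\geq1$.
Take a finite Galois extension of $F$ that contains the field cut out by $\xi$, the ray class field of $L_n$ used above, $\mu_{p^n}$, and the $p^n$-th roots of $W_{n,\emptyset}$.
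We also require that the cocycles from $Z$, reduced to $k_n$, factor through it.
By Chebotarev's theorem there are distinct primes $\fq_1,\dots,\fq_s\notin\Sigma\cup\Sigma'$ with Frobenius elements $\varphi_i$ that agree with $\tau g_i$ on this extension.
Put $\Sigma_n=\Sigma\cup\{\fq_1,\dots,\fq_s\}$.

The field $F(\mu_{p^n},W_{n,\emptyset}^{1/p^n})$ is unramified at $v_0$, so it is fixed by $\tau g_i$.
Lemma \ref{lem:tame} gives characters $\rho_i:G_F\to\Z/p^n$, totally ramified at $\fq_i$ and unramified elsewhere.
Put $\rho=\sum_i\rho_i$.

The decomposition group at $\fq_i$ acts trivially on $k_n(\ol\Psi^{-1}\varepsilon)$.
Every $x\in Z$ is unramified at $\fq_i$, and so is $\rho_j$ for $j\neq i$.
The residue of $\rho\cup x$ at $\fq_i$ is therefore the product of $x$ with the residue of $\rho_i$ modulo $p$, which is nonzero.
That is, it equals $c_ix(\varphi_i)\in k_n$ for some $c_i\in\F_p^\times$ independent of $x$.
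After multiplying each $\rho_i$ by a unit, we have
\begin{equation}\label{eq:cup}
\partial_{\fq_i}(-\rho\cup x)=x(\varphi_i)\in k_n\qquad(x\in Z).
\end{equation}

Consider the character $\Psi_n=\Psi\cdot(1+Y)^\rho$, with values in $R[[T,Y]]/((1+Y)^{p^n}-1)$.
We apply Lemma \ref{lem:block} at $Y=0$ and lift by Lemma \ref{lem:matrix}.
Then $C_{\Sigma_n}(\Psi_n)$ is represented by the reduction of a matrix over $R[[T,Y]]$ of the form
\[
M_n\equiv\begin{pmatrix}M_0&B_n\\0&E_n\end{pmatrix}+Y\begin{pmatrix}*&*\\A_n&*\end{pmatrix}\pmod{Y^2},
\qquad E_n=\diag(1-\Psi(\varphi_i)^{-1})_i.
\]
Let $\theta_n\in R[[T,Y]]$ be a lift of $\theta_{\Sigma_n}(\Psi_n)$.
Then
\begin{equation}\label{eq:bottom}
\theta_n(T,0)=\det E_n\cdot\theta_\Sigma(\Psi).
\end{equation}

\begin{lem}\label{lem:AB}
Modulo $T^{p^n}$, the matrix $\ol B_n$ induces $b$, and $\ol A_n$ restricts to $T^ha$ on $Z$.
\end{lem}

\begin{proof}
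Over $k_n$ we have $E_n=0$, so $B_n$ induces the connecting map $k_n^s\to Z'\otimes k_n$ of the Gysin triangle.
The prime $\fq_i$ splits completely in $L_n$.
The $i$-th basis vector goes to the class of the prime of $L_n$ determined by $\varphi_i$, and the Artin symbol of that prime is $\varphi_i$.
By \eqref{eq:tau} and \eqref{eq:g}, this class is $\beta(\tau g_i)=b_i$.

Next we compute the Bockstein map for $k_n[Y]/(Y^2)\to k_n$ on the class of $x\in Z$.
In terms of $M_n$, it sends the vector $(x,0)$ to $(*,A_nx)$, whose residues at the $\fq_i$ are the coordinates of $A_nx$.
In Galois cohomology it is $x\mapsto-\rho\cup x$, because $(1+Y)^{-\rho}=1-\rho Y$.
By \eqref{eq:cup}, the $i$-th coordinate of $A_nx$ is $x(\varphi_i)=\alpha(\tau g_i)(x)$.
We conclude by \eqref{eq:tau} and \eqref{eq:g}.
\end{proof}

\subsection{Passage to the limit}

The matrices $M_n$ for $n\geq1$ all have the same size, and $R[[T,Y]]$ is compact.
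Along a subsequence we therefore have $M_n\to M_\infty$ and $\theta_n\to\theta_\infty$.
Put $z_n=\det M_n$ and $z_\infty=\det M_\infty$.

Since $\Psi(\varphi_i)\in\xi(\tau)(1+T)^{p^n\Z_p}$, the matrices $E_n$ tend to $e1_s$.
By Lemma \ref{lem:AB}, $M_\infty$ has the form \eqref{eq:shape} with the prescribed $b$ and $T^ha$.
So, by Proposition \ref{prop:det}, the image of $z_\infty$ in $\OO[[T,Y]]$ is $\lambda$-negative for each of the quotients $\OO$.
In particular $\ol z_\infty\neq0$.

Fix $\OO$ and $\zeta\in\mu_{p^\infty}$.
Let a dash denote the image in $\OO[\zeta][[T]]$ under $Y\mapsto\zeta-1$, and suppose that $z_\infty'\neq0$.
For large $n$, the character $\Psi_n$ specializes to $\psi_T$ for an odd character $\psi$ of finite order.
Corollary \ref{cor:Wiles} then gives $\theta_n'/z_n'\in\OO[\zeta][[T]][1/p]$.
Choose $m$ with $p^m\nmid z_\infty'$.
Then $p^m\nmid z_n'$ for large $n$, so $p^m\theta_n'/z_n'\in\OO[\zeta][[T]]$ by Gauss's lemma.
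By compactness, $z_\infty'$ divides $p^m\theta_\infty'$.

Proposition \ref{prop:crit} now shows that $z_\infty$ divides $\theta_\infty$ in each $\OO[[T,Y]]$, and hence in $R[[T,Y]][1/p]$.
As $z_\infty$ is a non-zero-divisor modulo $p$, it divides $\theta_\infty$ in $R[[T,Y]]$.
Put $Y=0$ and use \eqref{eq:bottom}.
We find that $e^s\det M_0$ divides $e^s\theta_\Sigma(\Psi)$ in $R[[T]]$.
Since $e$ is a non-zero-divisor, this proves Theorem \ref{thm:div}.
\qed

\section{Trivial zeros and the proof of Theorem \ref{thm:lead}}\label{s:zero}

We keep the notation of Theorem \ref{thm:lead}.
By Corollary \ref{cor:Wiles} we have $u(0)\neq0$, and we must show that
\[
\kappa(\psi)=\frac{u(0)\,\dets M(0)}{L^*(\psi)}\in\C_p^\times
\]
equals $1$.
After recording the formal properties of $\kappa$ in \S\ref{ss:formal}, we distinguish two cases according to the restriction of $\psi$ to $G_{F(\mu_{p^\infty})}$.

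\subsection{Functorial properties}\label{ss:formal}

\begin{lem}\label{lem:kappa}
The following hold.
\begin{itemize}
\item[(1)] The number $\kappa(\psi)$ does not depend on $M$, $\Sigma$, or $\Sigma'$.
\item[(2)] Let $F_i/F_0$ be finite extensions of totally real fields, and let $\psi_i$ be odd characters of $G_{F_i}$ of finite order.
If $\sum_in_i\Ind_{G_{F_i}}^{G_{F_0}}\psi_i=0$ with $n_i\in\Z$, then $\prod_i\kappa(\psi_i)^{n_i}=1$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\lead$ for the first nonzero coefficient of a power series in $T$.
Then
\begin{equation}\label{eq:three}
\kappa(\psi)=\lead\theta_\Sigma(\psi_T)\cdot L^*(\psi)^{-1}\cdot\delta(\psi),\qquad\delta(\psi)=\frac{\dets M(0)}{\lead\det M}.
\end{equation}

(1) Over the local ring $\C_p[[T]]$, two representing matrices differ by identity blocks and changes of bases.
These multiply the numerator and the denominator of $\delta(\psi)$ by the same number.
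So $\delta(\psi)$ depends only on the complex over $\C_p[[T]]$ and on the regulator.

Adding a prime $v$ to $\Sigma$ multiplies both $\det M$ and $\theta_\Sigma(\psi_T)$ by $1-\psi_T(\varphi_v)^{-1}$, by Lemma \ref{lem:block}.
So it does not change $u$.
It multiplies both $\dets M(0)$ and $L^*(\psi)$ by $1-\psi(\varphi_v)^{-1}$ if this is nonzero, and by $\log N(v)$ otherwise.
Adding $v$ to $\Sigma'$ is treated in the same way, with the factor $1-N(v)\psi_T(\varphi_v)^{-1}$, which does not vanish at $T=0$.

(2) Choose $(\Sigma,\Sigma')$ for $F_0$ with $\Sigma$ large, and use the places above these sets for each $F_i$.
We may use the restriction of the character $\cyc\cdot$ of $F_0$ for every $F_i$.
This amounts to a substitution $T\mapsto(1+T)^c-1$ with $c\neq0$, which affects neither $u(0)$ nor $M(0)$.

We check that each factor in \eqref{eq:three} satisfies the product relation.
For $L^*$ this is the Artin formalism.
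For $\theta$ it is the Artin formalism at the points $T=\zeta-1$, which determine a power series.
Finally, $\delta(\pi)$ makes sense for any direct sum $\pi$ of the induced representations.
One uses the complex attached to a lattice in $\pi\otimes\cyc\cdot$, and the $\pi$-part of Dirichlet's regulator for a CM-field through which $\pi$ factors.
By the argument in (1), $\delta(\pi)$ depends only on the isomorphism class of $\pi$ over $\C_p$.
It is multiplicative in direct sums.
It is invariant under induction by Shapiro's lemma, which on the rational cohomology at $T=0$ is Frobenius reciprocity and so respects the regulator.
\end{proof}

\subsection{The non-cyclotomic case}\label{ss:generic}

\begin{prop}\label{prop:generic}
If $\psi$ is non-trivial on $G_{F(\mu_{p^\infty})}$, then $\kappa(\psi)=1$.
\end{prop}

\begin{proof}
Let $\OO$ be generated over $\Z_p$ by the values of $\psi$, and let $V\subset\Sigma$ be as in \eqref{eq:star}.
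Fix $n\geq1$, and let $K$ be the field cut out by $\psi$ and $\mu_{p^n}$.
Complex conjugation is central in $\Gal(K/F)$ and acts as $-1$ on $\mu_{p^n}$.
So $H^1(\Gal(K/F),\mu_{p^n})=0$, and $W_{n,V}$ injects into $K^\times/K^{\times p^n}$.
By Kummer theory, $G_K$ maps onto $\Hom(W_{n,V},\mu_{p^n})$.

Take an element of $G_{F(\mu_{p^n})}$ outside $\Ker\psi$ and multiply it by a suitable element of $G_K$.
Chebotarev's theorem then gives a prime $\fq\notin\Sigma\cup\Sigma'$ as in Lemma \ref{lem:tame} with $\psi(\varphi_\fq)\neq1$.
Let $\rho$ be the resulting character, and put
\[
R=\OO[x]/(x^{p^n}-1),\qquad\xi=\psi x^\rho,\qquad\Sigma_1=\Sigma\cup\{\fq\}.
\]

For $v\in V$, the character $\xi$ is unramified at $v$ and $\xi(\varphi_v)=x$.
Represent $C_{\Sigma_1}(\xi)$ by a matrix of the form \eqref{eq:block}, and lift it to a matrix $M$ representing $C_{\Sigma_1}(\xi_T)$.
By Theorem \ref{thm:div}, $\theta_{\Sigma_1}(\xi_T)=\tilde u\det M$ with $\tilde u\in R[[T]]$.
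At $T=0$ this reads
\[
(1-x^{-1})^{\#V}\bigl(\theta_{\Sigma_1\setminus V}(\xi)-\tilde u(0)\det M'\bigr)=0.
\]
So the second factor is a multiple of $1+x+\dots+x^{p^n-1}$.
Putting $x=1$ and using \eqref{eq:star}, we obtain
\[
(1-\psi(\varphi_\fq)^{-1})\,\theta_{\Sigma\setminus V}(\psi)\,(1-\kappa(\psi))\in p^n\OO.
\]
As $n$ and $\fq$ vary, the product of the first two factors takes finitely many values, all nonzero.
Hence $\kappa(\psi)=1$.
\end{proof}

\subsection{The cyclotomic case}\label{ss:cyclo}

We need a lemma on finite groups.
Recall that a character is \emph{monomial} if it is induced from a character of degree one of a subgroup.

\begin{lem}\label{lem:group}
Let $\cG$ be a finite group and $\cN$ a normal subgroup with cyclic quotient.
Let $J$ be the group generated by the monomial characters of $\cG$ without $\cN$-invariants.
If $\cH$ is a subgroup with $\cH\cN=\cG$, then $\Ind_\cH^\cG1-1\in J$.
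\end{lem}

\begin{proof}
For a subgroup $D$, write $\ol D$ for its image in $\cG/\cN$, and $[D]$ for the class of $\Ind_D^\cG1$ modulo $J$.
We show that $[D]$ depends only on $\ol D$.
This gives $[\cH]=[\cG]$, as required.

\emph{Step 1. If $D'\subset D$ are solvable and $\ol{D'}=\ol D$, then $[D']=[D]$.}
By a result of Uchida \cite{Uch} and van der Waall \cite{vdW}, $\Ind_{D'}^D1-1$ is a sum of monomial characters.
(One reduces to the case where $D'$ is maximal with trivial core.
Then $D=A\rtimes D'$ with $A$ abelian, and $D$ permutes the lines spanned by the characters of $A$ in the space of functions on $D/D'=A$.)
So $\Ind_{D'}^\cG1-\Ind_D^\cG1$ is a sum of monomial characters.
Its $\cN$-invariants have dimension $[\cG:D'\cN]-[\cG:D\cN]=0$.

\emph{Step 2. Two solvable subgroups with the same image are linked by a chain of inclusions and conjugations of solvable subgroups with that image.}
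We may assume that the image is all of $\cG/\cN$, and we call such subgroups supplements.
We use induction on $\#\cG$.
If $\cN=\cG$, every supplement is linked to the trivial group.
If $\cG$ has a non-trivial solvable normal subgroup $A$, we replace each supplement $D$ by $DA$ and apply the induction hypothesis to $\cG/A$.

Otherwise, fix a prime $\ell$ dividing $[\cG:\cN]$, and consider one linkage class.
It contains a cyclic supplement, which normalizes its own non-trivial Sylow $\ell$-subgroup.
Let $P\neq1$ be an $\ell$-subgroup of largest order that is normalized by a member of the class, and let $\cG_1$ be its normalizer.
Then $\cG_1\neq\cG$, so by induction the class contains all supplements lying in $\cG_1$.
Let $P_1\supset P$ be a Sylow $\ell$-subgroup of $\cG_1$.
The Frattini argument for the normal subgroup $P_1(\cG_1\cap\cN)$ shows that the normalizer of $P_1$ in $\cG_1$ maps onto $\cG/\cN$.
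This normalizer therefore contains a cyclic supplement, and so $P_1=P$ by maximality.
Being a Sylow subgroup of its own normalizer, $P$ is a Sylow subgroup of $\cG$.
Thus every class contains all supplements in the normalizer of some Sylow $\ell$-subgroup.
These normalizers are conjugate, so there is only one class.

\emph{Step 3.}
By the first two steps, for solvable $D$ the class $[D]$ depends only on $\ol D$.
For arbitrary $D$, Solomon's induction theorem \cite[Theorem 8.10]{Isa} gives $1_D=\sum_in_i\Ind_{D_i}^D1$ with $n_i\in\Z$ and $D_i$ solvable.
Taking $(D\cap\cN)$-invariants gives $1_{\ol D}=\sum_in_i\Ind_{\ol{D_i}}^{\ol D}1$.
The permutation characters attached to the distinct subgroups of a cyclic group are linearly independent.
So the sum of the $n_i$ with a given value of $\ol{D_i}$ is $1$ if that value is $\ol D$, and $0$ otherwise.
Hence $[D]=\sum_in_i[D_i]$ is the class of a solvable subgroup with image $\ol D$.
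\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lead}]
By Proposition \ref{prop:generic}, we may assume that $\psi$ factors through $\Gal(F(\mu_{p^\infty})/F)$.
Put $F_0=F\cap\Q(\mu_{p^\infty})$.
Then $\psi$ is the restriction of an odd character $\psi_0$ of $\Gal(\Q(\mu_{p^\infty})/F_0)$.
The unique $p$-adic prime of $F_0$ is totally ramified in this extension, so $\psi_0$ is ramified there.
If $\Sigma$ consists of this prime and the infinite places, there is no trivial zero.
Hence $\kappa(\psi_0)=1$ by evaluation at $T=0$.

Let $\widetilde F$ be the Galois closure of $F/F_0$, which is totally real.
Put $\cG=\Gal(\widetilde F/F_0)$ and $\cH=\Gal(\widetilde F/F)$, and let $\cN$ be the image of $G_{\Q(\mu_{p^\infty})}$ in $\cG$.
Then $\cG/\cN$ is cyclic because $p$ is odd, and $\cH\cN=\cG$ by the definition of $F_0$.
Twisting the relation of Lemma \ref{lem:group} by $\psi_0$, we obtain
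\[
\Ind_{G_F}^{G_{F_0}}\psi=\psi_0+\sum_in_i\Ind_{G_{F_i}}^{G_{F_0}}(\psi_0\chi_i).
\]
Here $F_0\subset F_i\subset\widetilde F$, and $\chi_i$ is a character of $\Gal(\widetilde F/F_i)$ that is non-trivial on the intersection of this group with $\cN$.
Thus $\psi_0\chi_i$ is odd and non-trivial on $G_{F_i(\mu_{p^\infty})}$.
Proposition \ref{prop:generic} over $F_i$ gives $\kappa(\psi_0\chi_i)=1$.
By Lemma \ref{lem:kappa}(2), $\kappa(\psi)=\kappa(\psi_0)=1$.
\end{proof}

By \S\ref{s:red}, the proof of Theorem \ref{thm:main} is now complete.

\end{document}
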